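\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Harmonic Measure for the Euclidean Distance in Higher Co-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma\subset\R^n$ be Ahlfors regular of dimension $d<n-1$. David, Feneuil, and Mayboroda attached a doubling harmonic measure to $L=-\diver\dist(\cdot,\Gamma)^{d+1-n}\nabla$, and left open its absolute continuity on Lipschitz graphs of dimension $d\ge2$. We show that the answer changes between dimensions $4$ and $5$. If $d\le4$, this measure is $A_\infty$ on every uniformly rectifiable set. If $d\ge5$, it is singular on a generic $C^1$ graph.

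We also show that the converse fails in all dimensions: for every real $d\in(0,n-1)$ there is a Cantor set whose harmonic measure with pole at infinity is Ahlfors regular of dimension $d$. The construction also applies to the regularized distances of large exponent, for which a converse was expected.
\end{abstract}

\maketitle

\section{Introduction}

When a domain of $\R^n$ has an $(n-1)$-dimensional boundary, the absolute continuity of its harmonic measure is essentially a matter of rectifiability. It holds, with $A_\infty$ bounds, on Lipschitz graphs \cite{Dah} and on uniformly rectifiable boundaries with enough connectedness \cite{HM}. Conversely, it forces rectifiability \cite{AHM}. A harmonic measure for thinner boundaries was introduced by David, Feneuil, and Mayboroda \cite{DFM1}. The aim of this paper is to determine how much of this picture holds for their model operator.

Throughout, $\Gamma\subset\R^n$ is a closed set which is Ahlfors regular of dimension $d\in(0,n-1)$. That is, it supports a measure $\sigma$ such that
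\begin{equation}\label{AR}
C_0^{-1}r^d\le\sigma(B(x,r))\le C_0r^d\quad\text{for }x\in\Gamma\text{ and }r>0.
\end{equation}
Then $\sigma$ is comparable to $\mathcal H^d|_\Gamma$. We set $\Omega=\R^n\sm\Gamma$ and
\begin{equation}\label{L}
m=n-d-1,\qquad\delta=\dist(\cdot,\Gamma),\qquad w=\delta^{-m},\qquad L=-\diver w\nabla.
\end{equation}
The main result of \cite{DFM1} is that $L$, like any operator with elliptic coefficients of size $w$, has a harmonic measure $\omega^X$ which is doubling and satisfies the comparison principle. This was extended to boundaries of mixed dimension in \cite{DFM3}. The natural improvement of doubling is the condition $\omega\in A_\infty(\sigma)$: for each $\eps>0$ there is $\tau>0$ such that, for every ball $B$ centered on $\Gamma$, $X\in\Omega\sm2B$, and Borel set $E\subset B\cap\Gamma$,
\[
\omega^X(E)<\tau\,\omega^X(B)\ \Longrightarrow\ \sigma(E)<\eps\,\sigma(B).
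\]

For $L$, this was proved in \cite{DFM2} when $d=1$ and $\Gamma$ is a graph with a small Lipschitz constant. The case $d\ge2$ is left open in the introduction of \cite{DFM1}. The obstacle is that $\delta$ depends on $\Gamma$ through a supremum, and the numbers $\beta_\infty$ of P.~Jones do not satisfy a Carleson condition in higher dimensions. Later work avoids it by changing the operator to
\begin{equation}\label{Lb}
L_\beta=-\diver D_\beta^{-m}\nabla,\qquad D_\beta(X)=\Big\{\int_\Gamma|X-y|^{-d-\beta}d\sigma(y)\Big\}^{-1/\beta},\quad\beta>0.
\end{equation}
The harmonic measure of $L_\beta$ is $A_\infty$ on small Lipschitz graphs \cite{DFM2}, and on all uniformly rectifiable sets by David and Mayboroda \cite{DM} and Feneuil \cite{Fen}. To our knowledge nothing more was known about $L$ itself. Our first two theorems settle the question in every dimension.

\begin{theorem}\label{T1}
Let $d\in\{1,2,3,4\}$, $n\ge d+2$, and let $\Gamma\subset\R^n$ be uniformly rectifiable of dimension $d$. Then the harmonic measure of $L$ lies in $A_\infty(\sigma)$, with bounds that depend only on $n$, $C_0$, and the uniform rectifiability constants.
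\end{theorem}

Denote by $C^1_0$ the Banach space of $C^1$ maps $F:\R^d\to\R^{n-d}$ such that $F$ and $\nabla F$ tend to $0$ at infinity.

\begin{theorem}\label{T2}
Let $d\ge5$ and $n\ge d+2$ be integers. For every $F$ in a dense $G_\delta$ subset of $C^1_0$, the harmonic measure of $L$ on the graph of $F$ is singular with respect to $\mathcal H^d$. In particular this happens on $C^1$ graphs with arbitrarily small Lipschitz constants.
\end{theorem}

Here is an informal reason for the threshold. A bump of height and width $\lambda$ on a plane decreases $\delta$ by about $\lambda$ at points of height $1$ whose projection lies within $\sqrt\lambda$ of the bump. So bumps that occupy a proportion $\lambda^{d/2}$ of the plane can change $w$ by $\lambda$ on a whole Whitney region. A Lipschitz graph has room to do this at $\lambda^{-d/2}$ scales, and the harmonic measure tolerates $\lambda^{-2}$ scales.

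Next we turn to the converse. It fails for $L_\beta$ when $\beta=n-d-2>0$, because of an algebraic identity found by David, Engelstein, and Mayboroda \cite{DEM}. The introduction of \cite{DM} puts forward the belief that, for all other $\beta$, the $A_\infty$ property implies uniform rectifiability. This is false for large $\beta$, and also for $L$.

\begin{theorem}\label{T3}
Let $n\ge2$ and let $d\in(0,n-1)$ be any real number. There is a pair $(\Gamma,\sigma)$ satisfying \eqref{AR}, with $\Gamma$ totally disconnected, and purely unrectifiable if $d$ is an integer, such that $\sigma$ is the harmonic measure of $L$ with pole at infinity. Consequently
\begin{equation}\label{comp}
C^{-1}\frac{\sigma(E)}{\sigma(B)}\le\frac{\omega^X(E)}{\omega^X(B)}\le C\frac{\sigma(E)}{\sigma(B)}
\end{equation}
for every ball $B$ centered on $\Gamma$, $X\in\Omega\sm2B$, and Borel set $E\subset B\cap\Gamma$. There is also $\beta_0=\beta_0(n,d)$ such that, for each $\beta\ge\beta_0$, the same statement holds with $L_\beta$ in place of $L$.
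\end{theorem}

In the last assertion the pair $(\Gamma,\sigma)$ depends on $\beta$, and $D_\beta$ is computed with this $\sigma$, as is allowed in \cite{DEM,DM}. We do not treat the remaining exponents $\beta<\beta_0$.

Let us say what is borrowed. The proof of Theorem \ref{T1} uses Tolsa's numbers $\alpha$ \cite{Tol}, and the divergence free field and integration by parts of \cite{Fen}, which originate in \cite{DEM}. Its new ingredient is Theorem \ref{Tgeo}, a Carleson estimate for $L^1$ averages of $\delta$. Theorem \ref{T2} accumulates small oscillations on lacunary scales, as in the examples of singular elliptic measures in \cite{MM,CFK}, but here the oscillations must be created by the boundary. Finally, the idea of correcting the harmonic measure of a Cantor set by adjusting its scales comes from the work of David, Jeznach, and Julia \cite{DJJ} on the Laplacian, where points on a sphere are also suggested. Cai, Jeznach, and Tolsa \cite{CJT} recently obtained such sets in the plane for all $d\in(0,1)$. No explicit potential is available for $L$, and we use barriers and a fixed point theorem instead.

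We write $A\ls B$ when $A\le CB$, and $A\approx B$ when $A\ls B\ls A$. The dependence of the constants is specified in each section.

\section{Green Functions with Pole at Infinity}

In this section we consider $-\diver a\nabla$, where $a$ is a function such that $C_1^{-1}w\le a\le C_1w$. Denote by $A_r(x)$ a point such that $|A_r(x)-x|\le r$ and $\delta(A_r(x))\approx r$. Besides Harnack chains and the interior estimates, we take the following facts from \cite{DFM1}, whose statements we number by chapter. Here $x\in\Gamma$, $B=B(x,r)$, and the constants depend on $n,d,C_0,C_1$.

\begin{enumerate}[(E1)]
\item (Lemmas 8.11 and 8.16.) Solutions that vanish on $\Gamma\cap2B$ satisfy Caccioppoli's inequality in $B$. There is $\theta>0$ such that a solution in $B$ with a continuous trace satisfies
\[
\osc_{B(x,s)}u\ls(s/r)^\theta\osc_Bu+\osc_{\Gamma\cap B(x,\sqrt{sr})}u,\qquad0<s<r.
\]
\item (Lemma 11.8 and Theorem 11.17.) If $u,v$ are positive solutions in $2B\cap\Omega$ that vanish on $2B\cap\Gamma$, then $u\ls u(A_r(x))$ and $u/v\approx u(A_r(x))/v(A_r(x))$ in $B\cap\Omega$.
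\item (Chapter 10, Lemma 11.11 and its proof.) The Green function $g(X,\cdot)$ is a positive solution in $\Omega\sm\{X\}$ that vanishes on $\Gamma$. We have $\omega^X(B)\approx r^{d-1}g(X,A_r(x))$ for $X\notin2B$, and $\int\psi\,d\omega^X=-\int a\nabla g(X,\cdot)\cdot\nabla\psi$ for $\psi\in C_0^\infty(\R^n\sm\{X\})$.
\item (Lemma 11.16.) $\omega^X(E)/\omega^X(B)\approx\omega^{A_r(x)}(E)$ for $E\subset B$ and $X\notin2B$.
\item (Proof of Lemma 2.3, Lemmas 5.3 and 5.5.) $\int_{B\cap\{\delta<\tau\}}w\ls\tau r^d$. Mollifications converge for the seminorm $\|\nabla u\|_{L^2(w)}$, and $C_0^\infty(\Omega)$ is dense among the functions of finite energy with zero trace.
\end{enumerate}
A solution that extends continuously by $0$ on $\Gamma$ has locally finite energy and zero trace, as one sees by applying Caccioppoli's inequality to $(|u|-\tau)_+$ and letting $\tau\to0$. So the two meanings of ``vanishing on $\Gamma$'' agree.

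A \emph{Green function with pole at infinity} is a positive solution $G$ in $\Omega$ that vanishes on $\Gamma$ (see \cite{DEM}). The corresponding harmonic measure $\omega^\infty$ is defined by
\begin{equation}\label{oinf}
\int\psi\,d\omega^\infty=-\int_\Omega a\nabla G\cdot\nabla\psi\quad\text{for }\psi\in C_0^\infty(\R^n).
\end{equation}
Weak convergence of measures will mean convergence against continuous functions with compact support.

\begin{lemma}\label{Lstab}
The function $G$ exists and is unique up to a multiplicative constant, and $\omega^\infty$ is a positive measure with support $\Gamma$.

Let $(\Gamma_k,a_k)$ satisfy our assumptions with uniform constants. Suppose that $\delta_k\to\delta$ locally uniformly in $\R^n$ and $a_k\to a$ locally uniformly in $\Omega$.
\begin{enumerate}[(i)]
\item If $X_k\in\Omega_k\cup\{\infty\}$ tends to $\infty$, then $c_k\omega_k^{X_k}\to\omega^\infty$ weakly for some $c_k>0$.
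\item If $X_k\to X\in\Omega$, then $\omega_k^{X_k}\to\omega^X$ weakly.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G,G'$ be two such functions. By (E2) on large balls, $c=\inf G'/G$ is finite. If $G'-cG$ did not vanish identically, (E2) would give $\inf(G'-cG)/G>0$, which is absurd. This proves the uniqueness.

Fix $Y\in\Omega$. In the situation of (i), let $G_k$ be the Green function with pole $X_k$, multiplied by the constant $c_k$ that makes $G_k(Y)=1$. By (E2), Harnack's inequality, and (E1), the $G_k$ are bounded and equicontinuous on each ball for $k$ large, and have bounded energy there. A subsequence converges locally uniformly, and weakly in $W^{1,2}_{loc}(\Omega)$, to a Green function $G$ with pole at infinity. By (E5) and Cauchy-Schwarz, the region $\{\delta<\tau\}$ contributes $O(\tau^{1/2})$ to $\int a_k\nabla G_k\cdot\nabla\psi$, uniformly for $k$ large. So we may pass to the limit in (E3) or \eqref{oinf}. A constant sequence $(\Gamma,a)$ with finite poles gives the existence of $G$ and $\omega^\infty(B)\approx r^{d-1}G(A_r(x))>0$. Then (i) follows from the uniqueness.

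For (ii), let $\psi\in C_0^\infty(\R^n)$. The solutions with data $\psi$ on $\Gamma_k$ are bounded and locally equicontinuous by (E1). Any limit is a bounded continuous solution equal to $\psi$ on $\Gamma$. There is only one such solution, by (E1) with $r\to\infty$.
\end{proof}

\section{The Distance to a Uniformly Rectifiable Set}\label{Sgeo}

In this section and the next, $\Gamma$ is uniformly rectifiable, and the constants depend only on the data of Theorem \ref{T1}.

We fix dyadic cubes on $\Gamma$ \cite{Ch,DS}. These form nested Borel partitions of $\Gamma$, indexed by $j\in\Z$. A cube $Q$ of generation $j$ has size $\ell(Q)=2^{-j}$, diameter $\ls\ell(Q)$, and measure $\sigma(Q)\approx\ell(Q)^d$. We write $R\subset Q$ when $R$ is $Q$ or a descendant of $Q$, and $Q^k$ for the $k$-th ancestor of $Q$. The Whitney regions
\[
W_Q=\{X\in\Omega:\ \ell(Q)\le\delta(X)=\dist(X,Q)\le2\ell(Q)\}
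\]
cover $\Omega$. Pick $x_Q\in Q$ and set $B_Q=B(x_Q,\Lambda\ell(Q))$, where the constant $\Lambda$ is large enough for the inclusions used below. Put
\[
\dist_Q(\mu,\mu')=\ell(Q)^{-d-1}\sup\Big\{\Big|\int f\,d(\mu-\mu')\Big|:\ f\text{ is $1$-Lipschitz, }\supp f\subset B_Q\Big\},
\]
and $\alpha(Q)=\min\{1,\inf_\mu\dist_Q(\sigma,\mu)\}$. The infimum runs over the flat measures $\mu=c\mathcal H^d|_P$, with $P$ a $d$-plane.

We say that numbers $b_Q$ satisfy the \emph{Carleson condition} when $\sum_{Q\subset Q_0}b_Q^2\,\sigma(Q)\ls\sigma(Q_0)$ for all cubes $Q_0$. Uniform rectifiability will only be used through Tolsa's theorem \cite[Theorem 1.2]{Tol}, which says that the $\alpha(Q)$ satisfy this condition. The next lemma is standard; compare with \cite[Section 3]{Tol}.

\begin{lemma}\label{Lplanes}
There are flat measures $\mu_Q=c_Q\mathcal H^d|_{P_Q}$, with $c_Q\approx1$ and $\dist(x_Q,P_Q)\le\ell(Q)$, such that, with $\Delta_Q=P_Q\cap\frac12B_Q$,
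\begin{align}
\int_{\Delta_Q}\delta(z)\,dz&\ls\alpha(Q)\ell(Q)^{d+1},\label{p1}\\
\dist_{Q^k}(\sigma,\mu_Q)&\ls\sum_{i=0}^k\alpha(Q^i)\quad\text{for }k\ge0,\label{p2}\\
\dist(y,P_Q)&\ls\sum_{R:\,y\in R\subset Q}\alpha(R)\ell(R)\quad\text{for }y\in Q.\label{p3}
\end{align}
\end{lemma}

\begin{proof}
If $\alpha(Q)$ is small we take an almost minimizer, and test against bump functions to get the bounds on $c_Q$ and $P_Q$. Otherwise we take $c_Q=1$ and any plane through $x_Q$. In both cases $\dist_Q(\sigma,\mu_Q)\ls\alpha(Q)$. Testing against $\delta$ times a cut-off function gives \eqref{p1}.

Let $R$ be a child of $Q$, and $\eps=\alpha(R)+\alpha(Q)$. Then $\dist_R(\mu_R,\mu_Q)\ls\eps$. We test against $\dist(\cdot,P_Q)$ times a cut-off function, and find that the average of $\dist(\cdot,P_Q)$ on $\Delta_R$ is $\ls\eps\ell(Q)$. As this function is the norm of an affine map,
\begin{equation}\label{p4}
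\dist(z,P_Q)\ls\eps(\ell(Q)+|z-x_Q|)\quad\text{for }z\in P_R.
\end{equation}
A bump function now gives $|c_R-c_Q|\ls\eps$. Hence $\dist_{Q^k}(\mu_R,\mu_Q)\ls\eps$ for all $k\ge0$, and \eqref{p2} follows from the triangle inequality. If $y\in R$, \eqref{p4} applied to the projection of $y$ on $P_R$ yields $\dist(y,P_Q)\le\dist(y,P_R)+C\eps\ell(Q)$. We iterate and get \eqref{p3}.
\end{proof}

The critical dimension requires a counting lemma.

\begin{lemma}\label{Lcount}
Let $d=4$, let $F\subset\Gamma$ be finite, and let $h$ be a power of $2$. If $\ell(Q)=2^kh$ with $k\ge0$, let $M(Q)$ be the number of cubes $R\subset Q$ of size $2^{\lfloor k/2\rfloor}h$ that meet $F$, and set $u(Q)=4^{-k}M(Q)$. Then $u(Q)\ls1$ and
\[
\sum_{Q:\,\ell(Q)\ge h}M(Q)\,u(Q)^{1/2}\ls\#F.
\]
\end{lemma}

\begin{proof}
Let $N_i$ be the number of cubes of size $2^ih$ that meet $F$. This is a nonincreasing sequence, and $N_0\le\#F$. Let $\ell(Q)=2^kh$ and $i=\lfloor k/2\rfloor$. For $0\le p\le k-i$, let $M_p(Q)$ count the cubes of size $2^{i+p}h$ in $Q$ that meet $F$. A comparison of measures shows that $M_p(Q)\ls4^k16^{-p}$. In particular $u(Q)\ls1$.

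The cubes of size $2^kh$ with $M(Q)=1$ contribute at most $2^{-k}\#F$, which is summable in $k$. If $M(Q)\ge2$, let $p\ge1$ be the first integer such that $M_p(Q)\le M(Q)/2$; it exists because $M_{k-i}(Q)=1$. Then $M(Q)<2M_{p-1}(Q)$, so $u(Q)\ls16^{-p}$ and
\[
M(Q)u(Q)^{1/2}\ls4^{-p}\big(M_0(Q)-M_p(Q)\big).
\]
These differences are nonnegative for all $Q$ and $p$. So the total contribution is at most a constant times
\[
\sum_{p\ge1}4^{-p}\sum_{k\ge0}\big(N_{\lfloor k/2\rfloor}-N_{\lfloor k/2\rfloor+p}\big)\le\sum_{p\ge1}4^{-p}\,2p\,N_0\ls\#F.\qedhere
\]
\end{proof}

\begin{theorem}\label{Tgeo}
If $d\le4$, the numbers
\[
\eta_Q=\ell(Q)^{-n-1}\int_{W_Q}|\delta(X)-\dist(X,P_Q)|\,dX
\]
satisfy the Carleson condition.
\end{theorem}

\begin{proof}
Fix $Q_0$. Let $Q\subset Q_0$, write $\ell=\ell(Q)$, and let $\pi$ be the orthogonal projection on $P_Q$. For $X\in W_Q$, set $z=\pi(X)\in\frac14B_Q$ and $t=|X-z|\ls\ell$. On one hand, $\delta(X)-t\le\delta(z)$. On the other hand, for $y\in Q$,
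\[
|X-y|^2\ge t^2-2t\dist(y,P_Q)+|z-\pi(y)|^2.
\]
If $t>\delta(X)$, then $t-\delta(X)\le(t^2-\delta(X)^2)/t$, and we recall that $\delta(X)=\dist(X,Q)$. So \eqref{p3} gives $(t-\delta(X))_+\ls\ell E_Q(z)$, where, for a small constant $c>0$,
\begin{equation}\label{EQ}
E_Q(z)=\sup_{y\in Q}\Big(\sum_{y\in R\subset Q}\alpha(R)\frac{\ell(R)}{\ell}-2c\frac{|z-\pi(y)|^2}{\ell^2}\Big)_+.
\end{equation}
Call $R\subset Q$ \emph{steep} if $d=4$ and $\alpha(R)>\ell(R)/\ell$, and \emph{mild} otherwise. Then $E_Q\le E'_Q+E''_Q$, where these functions are defined as in \eqref{EQ}, with $c$ in place of $2c$, and with only the mild or the steep cubes respectively. Let $e'_Q$ and $e''_Q$ be their averages on $\Delta_Q$. By \eqref{p1}, $\eta_Q\ls\alpha(Q)+e'_Q+e''_Q$. So it is enough to prove that
\begin{equation}\label{goal}
\sum_{Q\subset Q_0}\big((e'_Q)^2+(e''_Q)^2\big)\sigma(Q)\ls\sum_{R\subset Q_0}\alpha(R)^2\sigma(R).
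\end{equation}

\medskip\noindent{\bf Step 1: the mild cubes.}
Write $c=\sum_{k\ge0}\theta_k$ with $\theta_k=c'2^{-k/6}$. Then $E'_Q\le\sum_kf_k$, where $f_k$ is defined as in \eqref{EQ}, with $\theta_k$ in place of $2c$ and only the mild cubes of size $2^{-k}\ell$. Such a cube $R$ contributes at most $\alpha(R)2^{-k}$ to $f_k$, and only on a disk of radius $C\ell(2^{-k}+\alpha(R)^{1/2}2^{-5k/12})$. Since $\sigma(R)/\sigma(Q)\approx2^{-kd}$,
\[
\ell^{-d}\int_{\Delta_Q}f_k^2\ls\sum_R\alpha(R)^2\frac{\sigma(R)}{\sigma(Q)}\Big(2^{-2k}+\alpha(R)^{d/2}2^{-k(2-7d/12)}\Big).
\]
The last factor is $\ls2^{-k/4}$. This is clear when $d\le3$, and when $d=4$ we use $\alpha(R)\le2^{-k}$. By Cauchy-Schwarz,
\[
(e'_Q)^2\sigma(Q)\ls\sum_{R\subset Q}\Big(\frac{\ell(R)}{\ell(Q)}\Big)^{1/8}\alpha(R)^2\sigma(R),
\]
and we can sum over $Q$.

\medskip\noindent{\bf Step 2: the steep cubes.}
Now $d=4$. If $\alpha(R)>0$, let $h(R)$ be the smallest power of $2$ which is at least $\alpha(R)^{1/2}\ell(R)$; thus $h(R)\le\ell(R)$. Set $F_h=\{x_R:\ R\subset Q_0,\ h(R)=h\}$, and observe that
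\begin{equation}\label{Fh}
\sum_hh^4\,\#F_h\ls\sum_{R\subset Q_0}\alpha(R)^2\sigma(R).
\end{equation}
Let $y\in Q$ lie in a steep cube, and let $h=h(R_0)$ be the largest value of $h(R)$ among the steep cubes that contain $y$. For these cubes $\alpha(R)\ell(R)\le\min\{\ell(R),h^2/\ell(R)\}$, so $\sum\alpha(R)\ell(R)\ls h$. Also $\ell(R_0)^2\le h\ell$, because $R_0$ is steep. So $y$ contributes at most $Ch/\ell$ to $E''_Q(z)$, and only if $|z-\pi(x_{R_0})|\ls\sqrt{h\ell}$.

For $h=2^{-k}\ell$, let $M_k$ and $u_k$ be the numbers $M(Q)$ and $u(Q)$ of Lemma \ref{Lcount} for the set $F_h$. The $C\sqrt{h\ell}$-neighborhood of $\pi(F_h\cap Q)$ in $P_Q$ has measure $\ls M_k(h\ell)^2=u_k\ell^4$. Therefore $e''_Q\ls\sum_{k\ge0}2^{-k}u_k$.

Put $S=\sup_k4^{-k}u_k^{3/2}$. Then $u_k\ls\min\{1,(4^kS)^{2/3}\}$. We cut the sum where $4^kS\approx1$ and get $e''_Q\ls S^{1/2}$. Hence
\[
(e''_Q)^2\sigma(Q)\ls\sum_{k\ge0}4^{-k}u_k^{3/2}\ell^4=\sum_{k\ge0}(2^{-k}\ell)^4M_ku_k^{1/2}.
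\]
We sum over $Q$ with $h=2^{-k}\ell(Q)$ fixed, apply Lemma \ref{Lcount}, and then sum over $h$ with \eqref{Fh}. This proves \eqref{goal}.
\end{proof}

\section{Absolute Continuity in Dimensions at Most Four}

We now prove Theorem \ref{T1}. First we build an approximate Green function. For $X\in\Omega$ and $j=1,2$, set
\[
I_j(X)=\int_\Gamma\frac{d\sigma(y)}{|X-y|^{d+j}},\qquad H(X)=\int_\Gamma\frac{X-y}{|X-y|^n}\,d\sigma(y),\qquad\Theta=\frac{\kappa_{m+1}\kappa_2^2}{\kappa_1^3}\,\frac{I_1^3}{I_2^2},
\]
where $\kappa_j=\int_{\R^d}(1+|y|^2)^{-(d+j)/2}dy$. The field $H$ is divergence free. By \eqref{AR}, $|H|\ls w$, $I_j\approx\delta^{-j}$, $\Theta\approx\delta$, and $|\nabla\Theta|\ls1$.

\begin{lemma}\label{LV}
Let $d\le4$. The field $V=\nabla\Theta-H/w$ is bounded, and the numbers $v_Q=\ell(Q)^{-n}\int_{W_Q}|V|$ satisfy the Carleson condition.
\end{lemma}

\begin{proof}
Set $a_Q=\sum_{i\ge0}2^{-i}\alpha(Q^i)$. These numbers satisfy the Carleson condition, by Cauchy-Schwarz and because $\sum_{Q\subset Q_0}\alpha(Q^i)^2\sigma(Q)\ls(i+1)\sigma(Q_0)$. By Theorem \ref{Tgeo}, it is enough to show that $v_Q\ls a_Q+\eta_Q$. As $V$ is bounded, we may assume that $\alpha(Q)$ is small.

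Write $\ell=\ell(Q)$ and $t=\dist(\cdot,P_Q)$. Since $\delta$ is Lipschitz, \eqref{p1} implies that $\delta\le\ell/4$ on $P_Q\cap\frac14B_Q$. Thus $t\ge3\ell/4$ on $W_Q$. Let $X\in W_Q$, and let $K$ be smooth on $\R^n\sm\{0\}$ and homogeneous of degree $-s\le-d-1$. Outside $B(X,\ell/2)$, which meets neither $\Gamma$ nor $P_Q$, a partition of unity splits $K(X-\cdot)$ into pieces supported in the $B_{Q^k}$, $k\ge0$, with Lipschitz norms $\ls(2^k\ell)^{-s-1}$. By \eqref{p2},
\[
\Big|\int K(X-y)\,d(\sigma-\mu_Q)(y)\Big|\ls\sum_{k\ge0}(2^k\ell)^{d-s}\sum_{i\le k}\alpha(Q^i)\ls\ell^{d-s}a_Q.
\]
This applies to $I_j$, $\nabla I_j$, and $H$, because $n-1\ge d+1$. With $\mu_Q$ in place of $\sigma$, we would have $I_j=c_Q\kappa_jt^{-j}$, $\Theta=c_Q\kappa_{m+1}t$, and $H=c_Q\kappa_{m+1}t^{-m}\nabla t$. It follows that
\[
|\nabla\Theta-c_Q\kappa_{m+1}\nabla t|+|t^mH-c_Q\kappa_{m+1}\nabla t|\ls a_Q\quad\text{on }W_Q.
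\]
So $|V|\ls a_Q+|\delta-t|/\ell$ on $W_Q$, and we integrate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Feneuil and Poggi \cite[Theorem 1.22]{FP} (and Fubini's theorem), $\omega\in A_\infty(\sigma)$ as soon as the solutions $u(X)=\omega^X(E)$ satisfy
\begin{equation}\label{CME}
\int_{B(x,r)}|\nabla u|^2\delta^{d+2-n}\ls r^d\quad\text{for }x\in\Gamma\text{ and }r>0,
\end{equation}
uniformly in the Borel set $E$. We prove \eqref{CME} for any solution with $|u|\le1$.

Let $W_Q^*$ be the $\ell(Q)/2$-neighborhood of $W_Q$. These sets have bounded overlap. Since $|\nabla w|\le mw/\delta$, the interior $C^1$ estimates \cite[Theorem 8.32]{GT} and Poincar\'e's inequality give
\begin{equation}\label{grad}
|\nabla u|\ls\delta^{-1}\qquad\text{and}\qquad\sup_{W_Q}|\nabla u|^2\ls\ell(Q)^{-n}\int_{W_Q^*}|\nabla u|^2.
\end{equation}
This is what will allow us to control $V$ in $L^1$ only.

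Let $0<\tau<r$. Take $\psi=\psi_1\psi_2$, where $\psi_1$ is a standard cut-off between $B(x,r)$ and $B(x,2r)$, and $\psi_2=\min\{1,(\delta/\tau-1)_+\}$. By (E5), $\int w|\nabla\psi|\ls r^d$. Let $\mathcal Q$ be the set of cubes such that $W_Q$ meets $\supp\psi$. They have size at most $2r$ and lie in $B(x,Cr)$. The oscillation $o_Q$ of $\psi$ on $W_Q^*$ is $\ls\ell(Q)/r$ unless $\ell(Q)\approx\tau$, so $\sum_{\mathcal Q}o_Q\sigma(Q)\ls r^d$.

Set $I=\int w\Theta\psi^2|\nabla u|^2<\infty$. We test the equation against $u\Theta\psi^2$, write $w\nabla\Theta=H+wV$, and use $\diver H=0$. This yields
\[
I=\int u^2\psi\,H\cdot\nabla\psi-2\int wu\Theta\psi\,\nabla u\cdot\nabla\psi-\int wu\psi^2\,\nabla u\cdot V.
\]
The first two terms are $\ls\int w|\nabla\psi|\ls r^d$. By \eqref{grad},
\[
\ell(Q)\sup_{W_Q}\psi|\nabla u|\ls\Big(\frac1{\sigma(Q)}\int_{W_Q^*}w\Theta\psi^2|\nabla u|^2\Big)^{1/2}+o_Q.
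\]
So by Lemma \ref{LV} the third term is at most a constant times
\[
\sum_{Q\in\mathcal Q}v_Q\,\sigma(Q)\,\ell(Q)\sup_{W_Q}\psi|\nabla u|\ls r^{d/2}I^{1/2}+r^d.
\]
Hence $I\ls r^d$. We let $\tau\to0$ and obtain \eqref{CME}.
\end{proof}

\section{Singular Harmonic Measure on Graphs}

The goal of this section is Theorem \ref{T2}. We start with a periodic graph, then superpose many scales, and conclude with Baire's theorem. Write $X=(x,t)\in\R^d\times\R^{m+1}$ and $r=|t|$, and fix a unit vector $e\in\R^{m+1}$.

Fix $s\in(0,1)$, and $b\in C_0^\infty(B(0,1))$ on $\R^d$ with $0\le b\le1$, $b(0)=1$, and $|\nabla b|\le2$. Let $M$ be a large integer, and set $\lambda=M^{-2}$,
\[
\mathcal Z=\{p\in M^{-1}\Z^d:\ \cos(2\pi p_1)\ge1/2\},\qquad f(x)=\lambda\sum_{p\in\mathcal Z}b\Big(\frac{s(x-p)}\lambda\Big).
\]
The bumps are supported in the disjoint closed balls $\overline B(p,\lambda/s)$. So $0\le f\le\lambda$, $|\nabla f|\le2s$, and $\supp f$ has density $\ls\lambda^{d/2}$. Let $\Gamma_\lambda$ be the graph of $fe$. Our constants may depend on $n,d,s$, but not on $M$.

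\begin{lemma}\label{Lper}
Let $\nu_\lambda$ be the projection on $\R^d$ of the measure $\omega^\infty$ of $\Gamma_\lambda$. It is $\Z^d$-periodic and, for $M$ large and $\mathbb T=[0,1)^d$,
\[
\int_{\mathbb T}\cos(2\pi x_1)\,d\nu_\lambda\ge c\lambda\,\nu_\lambda(\mathbb T).
\]
\end{lemma}

\begin{proof}
Choose a smooth $\chi$ with $\chi=1$ on $[0,1]$, $\chi=0$ on $[4,\infty)$, and $-1/2\le\chi'\le0$. The map $\Psi(x,t)=(x,t+\chi(r/\lambda)f(x)e)$ is a bi-Lipschitz diffeomorphism that sends $\R^d$ to $\Gamma_\lambda$. It transforms $L$ into $-\diver r^{-m}\mathcal A\nabla$, where $\mathcal A$ is periodic, symmetric, and uniformly elliptic. Outside $S=\supp f\times\{r\le4\lambda\}$, $\Psi$ is the identity and $\mathcal A=(r/\delta)^mI$. Set $\mathcal B=\mathcal A-I$.

Since $|\delta-r|\le\lambda$, we have $|\mathcal B|\ls\min\{1,\lambda/r\}$. If $x\notin\supp f$, then $\delta\le r$, so $\mathcal B$ is a nonnegative scalar. For $Y=(y,f(y)e)$ we have $|X-Y|^2\ge|x-y|^2+r^2-2rf(y)$, whence
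\begin{equation}\label{Bzero}
\mathcal B(x,t)=0\quad\text{when }\dist(x,\mathcal Z)>\lambda/s+\sqrt{2\lambda r}.
\end{equation}
As $M^2\lambda=1$, the set of $x\in\mathbb T$ where $\mathcal B(x,t)\ne0$ has measure $\ls\min\{1,(\lambda+r)^{d/2}\}$. We integrate on $\mathbb T\times\R^{m+1}$ against $d\mu=r^{-m}dx\,dt$, which is $dx\,dr\,d\theta$ in polar coordinates. Since $d>2$,
\begin{equation}\label{BL2}
\int|\mathcal B|^2d\mu\ls\int_0^\infty\min\{1,\lambda/r\}^2\min\{1,(\lambda+r)^{d/2}\}\,dr\ls\lambda^2.
\end{equation}

Next we construct the Green function. For $R\le\infty$, let $\mathcal V_R$ be the completion, for the norm $\|\nabla\psi\|_{L^2(\mu)}$, of the smooth periodic functions supported in some region $\{r_1\le r\le r_2\}$ with $0<r_1<r_2<R$. For $R$ finite, the Lax-Milgram theorem gives $\varphi_R\in\mathcal V_R$ such that
\[
\int\mathcal A\nabla\varphi_R\cdot\nabla\psi\,d\mu=-\int\mathcal B\nabla r\cdot\nabla\psi\,d\mu\quad\text{for }\psi\in\mathcal V_R.
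\]
By \eqref{BL2}, $\|\nabla\varphi_R\|_{L^2(\mu)}\ls\lambda$. Since $\int\nabla r\cdot\nabla\psi\,d\mu=0$ on $\mathcal V_R$, the function $r+\varphi_R$ is a solution in $\{0<r<R\}$. Its negative part lies in $\mathcal V_R$, and testing against it shows that $r+\varphi_R\ge0$. Let $\varphi\in\mathcal V_\infty$ be a weak limit as $R\to\infty$. Then $r+\varphi$ is a nonnegative solution with zero trace, and it is not zero because $\nabla r\notin L^2(\mu)$. So $G=(r+\varphi)\circ\Psi^{-1}$ is the Green function with pole at infinity, and $\nu_\lambda$ is periodic.

By \eqref{oinf}, (E5), and a partition of unity,
\[
\int_{\mathbb T}\psi(x,0)\,d\nu_\lambda=-\int\mathcal A\nabla(r+\varphi)\cdot\nabla\psi\,d\mu
\]
whenever $\psi$ is periodic and Lipschitz, with $|\psi|+|\nabla\psi|\ls e^{-r}$. The choice $\psi=e^{-r}$ gives $\nu_\lambda(\mathbb T)\ls1$.

Now take $\psi=\cos(2\pi x_1)e^{-2\pi r}$. It solves $\diver r^{-m}\nabla\psi=0$, so $\int\nabla\varphi\cdot\nabla\psi\,d\mu=0$. Also $\int\nabla r\cdot\nabla\psi\,d\mu=0$, because the cosine has mean zero. The term with $\mathcal B\nabla\varphi$ is $O(\lambda^2)$ by \eqref{BL2}. In the term with $\mathcal B\nabla r$, the region $x\in\supp f$ contributes $O(\lambda^{d/2})$. Altogether,
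\[
\int_{\mathbb T}\cos(2\pi x_1)\,d\nu_\lambda=2\pi\int_{x\notin\supp f}\mathcal B\cos(2\pi x_1)e^{-2\pi r}d\mu+O(\lambda^2).
\]
Where the cosine is negative, $\dist(x,\mathcal Z)\ge1/12$, so by \eqref{Bzero} the integrand vanishes unless $r\ge c/\lambda$. This part is $O(\lambda^2)$, and elsewhere the integrand is nonnegative. Finally suppose that $1\le r\le2$, $t\cdot e\ge1/2$, and $|x-p|\le1/(2M)$ for some $p\in\mathcal Z$. Then
\[
\delta(X)^2\le|X-(p,\lambda e)|^2\le\lambda/4+r^2-\lambda+\lambda^2\le r^2-\lambda/2.
\]
Thus $\mathcal B\ge c\lambda$ and $\cos(2\pi x_1)\ge1/4$ on a set of $\mu$-measure at least $c$. The lemma follows.
\end{proof}

Let us localize this. Choose a nonnegative $\vartheta\in C_0^\infty((0,4)^d)$ whose integer translates add up to $1$, and set $\zeta(x)=\vartheta(x)\cos(2\pi x_1)$ and $J_0=[0,4)^d$. Notice that $|\zeta|\le1$ and $\int\zeta\,dx=0$.

\begin{lemma}\label{Lloc}
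There is $c_1>0$ with the following property. Given $C_0$ and a large $M$, we can find $R\ge10d$ such that, if $\Gamma$ satisfies \eqref{AR},
\[
|\dist(\cdot,\Gamma)-\dist(\cdot,\Gamma_\lambda)|\le1/R\quad\text{on }B(0,R),
\]
and $X\in\Omega\sm B(0,R)$, then the measure $\nu(E)=\omega^X(E\times B(0,1))$ satisfies $\int\zeta\,d\nu\ge c_1\lambda\,\nu(J_0)$.
\end{lemma}

\begin{proof}
Take $c_1=5^{-d}c/2$, with $c$ as in Lemma \ref{Lper}, and suppose that there are counterexamples $(\Gamma_k,X_k)$ with $R\to\infty$. By Lemma \ref{Lstab}, $c_k\omega_k^{X_k}$ tends weakly to the measure $\omega^\infty$ of $\Gamma_\lambda$. For $k$ large, $\Gamma_k\cap(\overline{J_0}\times B(0,1))$ lies in $\{r<1/2\}$. Hence $c_k\int\zeta\,d\nu_k\to\int_{\mathbb T}\cos(2\pi x_1)d\nu_\lambda$, while $\limsup c_k\nu_k(J_0)\le5^d\nu_\lambda(\mathbb T)$. This contradicts Lemma \ref{Lper}.
\end{proof}

The assumption $d\ge5$ is needed in the next lemma.

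\begin{lemma}\label{Lpatch}
Let $d\ge5$, $C_0\ge1$, $\eta\in(0,1)$, and $U=(0,4)^d\times B(0,1)$. There is $g\in C_0^\infty((0,4)^d)$, with $|g|+|\nabla g|\le\eta$, that has the following property. If $\Gamma$ satisfies \eqref{AR} and coincides with the graph of $ge$ in $U$, and if $X\in\Omega\sm U$, then there is a Borel set $E\subset(0,4)^d$ such that
\[
|E|\ge4^d-\eta\qquad\text{and}\qquad\omega^X(E\times B(0,1))\le\eta\,\omega^X(U).
\]
\end{lemma}

\begin{proof}
Take $s=\eta/4$, $M$ large, $R$ as in Lemma \ref{Lloc}, and $N=\lceil\lambda^{-9/4}\rceil$. Let $\tau$ be the inverse of an integer, with $\tau R/\lambda$ small enough. For $1\le j\le N$, the function $f_j(x)=\tau^jf(\tau^{-j}x)$ is a sum of bumps supported in closed balls of radius $\tau^j\lambda/s$, which we call the balls of generation $j$. We keep a bump if its ball is contained in $(0,4)^d$ and meets no ball of an earlier generation. Let $g$ be the sum of the bumps that we keep. Their supports are disjoint, so $|g|+|\nabla g|\le\lambda+2s\le\eta$.

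Cut $J_0$ into cubes $J=x_J+[0,4\tau^j)^d$ of generation $j$, with $x_J\in4\tau^j\Z^d$. For $1\le j\le N$, call $J$ \emph{good} if $B(x_J,3R\tau^j)$ is contained in $(0,4)^d$ and meets no ball of generation less than $j$. A point of a cube that is not good lies within $4R\tau$ of $\partial J_0$, or in the double of a ball of some generation. So the union of these cubes has measure
\begin{equation}\label{bad}
\ls R\tau+N\lambda^{d/2}\ls\lambda^{1/4}.
\end{equation}

Let $\nu$ be the projection on $\R^d$ of $\omega^X|_U/\omega^X(U)$, and let $J$ be a good cube of generation $j$. On $B(x_J,(2R+2)\tau^j)$ all the bumps of $f_j$ are kept and there is no earlier bump, so $|g-f_j|\le\lambda\tau^{j+1}$ there. After a translation by $-x_J$ and a dilation by $\tau^{-j}$, the assumptions of Lemma \ref{Lloc} are thus satisfied. The function $\zeta$ has mean zero, and oscillates by at most $C\tau\le c_1\lambda/4$ on each rescaled child $J'$ of $J$. Therefore
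\[
\sum_{J'}\Big|\frac{\nu(J')}{\nu(J)}-\frac{|J'|}{|J|}\Big|\ge\frac{c_1\lambda}2.
\]
For probability vectors, Cauchy-Schwarz gives $(\sum|a_i-b_i|)^2\le8(1-\sum\sqrt{a_ib_i})$. Hence
\[
\sum_{J'}\sqrt{\nu(J')|J'|}\le(1-c_2\lambda^2)\sqrt{\nu(J)|J|},\qquad c_2=c_1^2/32.
\]
Let $\mathcal G$ be the set of cubes of generation $N+1$ whose ancestors of generations $1,\dots,N$ are all good. By induction,
\[
\sum_{J\in\mathcal G}\sqrt{\nu(J)|J|}\le2^d(1-c_2\lambda^2)^N\le2^d\exp(-c_2\lambda^{-1/4}).
\]
Let $E$ be the part in $(0,4)^d$ of the union of the $J\in\mathcal G$ such that $\nu(J)\le4^{-d}\eta|J|$. Then $\nu(E)\le\eta$. The other cubes of $\mathcal G$ have total volume at most $4^d\eta^{-1/2}\exp(-c_2\lambda^{-1/4})$. With \eqref{bad}, this gives $|E|\ge4^d-\eta$ for $M$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For $F\in C^1_0$, let $\nu_F$ be the projection on $\R^d$ of the harmonic measure of the graph of $F$ with pole $(0,F(0)+e)$. Let $\mathcal O_k$ be the set of $F$ for which some compact set $K\subset[-k,k]^d$ satisfies
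\[
|[-k,k]^d\sm K|<1/k\qquad\text{and}\qquad\nu_F(K)<1/k.
\]
By Lemma \ref{Lstab}(ii), $\nu_F(K)$ is upper semicontinuous in $F$, so $\mathcal O_k$ is open. If $F\in\bigcap_k\mathcal O_k$, the absolutely continuous part of $\nu_F$ vanishes. The harmonic measure is then singular, for this pole and hence for all poles by Harnack's inequality. It remains to show that $\mathcal O_k$ is dense.

Any element of $C^1_0$ can be approximated by a function $F$ that is affine on finitely many disjoint closed cubes, which fill $[-k,k]^d$ up to a set of measure $1/(4k)$. Indeed, on each cube of a fine grid we interpolate with the tangent map, using a cut-off function equal to $1$ on a fixed large part of the cube, and we use the uniform continuity of the gradient. Let $C_0$ be a regularity constant for all graphs with Lipschitz constant at most $\|\nabla F\|_\infty+1$. Let $\eta$ be small, and $g$ as in Lemma \ref{Lpatch}.

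In the interior of the flat pieces of the graph of $F$, choose finitely many disjoint closed $d$-cubes $T$ whose projections fill $[-k,k]^d$ up to a set of measure $1/(2k)$. Each $T$ is the image of $[0,4]^d\times\{0\}$ by a similarity $S_T$ of $\R^n$. We take the $T$ so small that the boxes $S_T(U)$ are disjoint, meet the graph only in $T$, and stay away from the pole. Replace each $T$ by the image under $S_T$ of the graph of $ge$ over $[0,4]^d$. By the inverse function theorem, for $\eta$ small the new set is the graph of some $F'\in C^1_0$ with $\|F'-F\|_{C^1}\le C_F\eta$.

Since $L$ is invariant under similarities, Lemma \ref{Lpatch} applies in each box. The union of the resulting sets projects on a set $E'$ with $\nu_{F'}(E')\le\eta$ and $|[-k,k]^d\sm E'|\le1/(2k)+C_{F,k}\eta$. A large compact subset of $E'$ shows that $F'\in\mathcal O_k$ when $\eta$ is small.
\end{proof}

\section{Cantor Sets with Ahlfors Regular Harmonic Measure}

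We finally prove Theorem \ref{T3}. Now $d\in(0,n-1)$ is arbitrary. Choose $s$ and then $\gamma>0$ such that
\[
\max\{0,d-1\}<s<d,\qquad\gamma<\tfrac12\min\{m,1\},\qquad(n-1+\gamma)s<(n-1)d.
\]
Let $h>0$ be small, and let $z_1,\dots,z_N$ be a maximal $h$-separated subset of the unit sphere, so that $N\approx h^{1-n}$. Unless we say otherwise, the constants depend only on $n,d,s,\gamma$. It is important that they do not depend on $h$.

\subsection{A family of Cantor sets}
Consider a tree in which each vertex $Q$ has a parent $\widehat Q$ and $N$ children $Q_1,\dots,Q_N$, and any two vertices have a common ancestor. Fix a vertex $O$. Let $\mathcal P$ be the set of families $p=(p_Q)$ such that
\[
h^{n-1+\gamma}\le p_Q\le h^{n-1-\gamma}\qquad\text{and}\qquad\sum_ip_{Q_i}=1\quad\text{for all }Q.
\]
For $h$ small this set is nonempty, convex, and compact for the product topology. Given $p\in\mathcal P$, define masses, sizes, and centers by $\sigma(O)=1$, $x_O=0$, and
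\[
\sigma(Q)=p_Q\sigma(\widehat Q),\qquad\ell(Q)=\sigma(\widehat Q)^{1/d},\qquad x_{Q_i}=x_Q+\ell(Q)z_i.
\]
Thus all the children of $Q$ have the same size $\eps_Q\ell(Q)$, where $\eps_Q=p_Q^{1/d}$. Notice that $\eps_-\le\eps_Q\le\eps_+$, with $\eps_\pm=h^{(n-1\mp\gamma)/d}$, and that $\eps_+/h\to0$ as $h\to0$ because $\gamma<m$.

Let $\Gamma_Q$ be the set of limits of the centers along the descending chains that start from $Q$, and let $\Gamma=\bigcup_Q\Gamma_Q$. For $h$ small,
\begin{equation}\label{sep}
\Gamma_Q\subset B(x_Q,2\ell(Q))\qquad\text{and}\qquad\dist(\Gamma_Q,\Gamma\sm\Gamma_Q)\ge h\ell(\widehat Q)/2.
\end{equation}
So $\Gamma$ is closed and totally disconnected. It carries a measure $\sigma$ such that $\sigma(\Gamma_Q)=\sigma(Q)=p_Q\ell(Q)^d$. By \eqref{sep}, \eqref{AR} holds, with a constant that depends on $h$ but not on $p$.

Each $\Gamma_Q$ comes within $2h\ell(Q)$ of every point of a sphere of radius $\ell(Q)$. Hence $\Gamma$ has no tangent plane anywhere and, by \eqref{AR}, no approximate tangent plane. It is therefore purely unrectifiable when $d$ is an integer.

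Set $T(p)_Q=\omega^\infty(\Gamma_Q)/\omega^\infty(\Gamma_{\widehat Q})$. A fixed point of $T$ is a set for which $\omega^\infty$ is a multiple of $\sigma$. We need to show that $T$ maps $\mathcal P$ to itself.

\subsection{The distribution of mass among the children}
Fix $p$ and $Q$, and normalize so that $x_Q=0$ and $\ell(Q)=1$. Write $\eps=\eps_Q$, $\Gamma_i=\Gamma_{Q_i}\subset B(z_i,2\eps)$, $B_i=B(z_i,h/4)$, and $B_i'=B(z_i,h/8)$. By \eqref{sep}, $\delta=\dist(\cdot,\Gamma_Q)$ on $B(0,4)$, and $\delta(X)\approx|X-z_i|$ when $3\eps\le|X-z_i|\le h/2$. Put
\[
\kappa=\Big(\int_\eps^h\rho^{-d}d\rho\Big)^{-1}\qquad\text{and}\qquad q=\kappa h^{1-d}.
\]
Let $\kappa_i$ be the infimum of $\int w|\nabla\varphi|^2$ over the $\varphi\in C_0^\infty(B_i)$ that equal $1$ near $\Gamma_i$. The minimizer $V_i$, in the closure of this class, is a solution in $B_i\sm\Gamma_i$. It is continuous by (E1), and equals $1$ on $\Gamma_i$ and $0$ on $\partial B_i$.

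\begin{lemma}\label{Lcap}
For $h$ small, $\kappa_i\approx\kappa$, and $V_i\approx q$ on $\partial B_i'$.
\end{lemma}

\begin{proof}
Radial functions give $\kappa_i\ls\kappa$. Conversely, let $\varphi$ be admissible, with energy $\mathcal E$, and let $a$ be its average on $\{3\eps<|X-z_i|<4\eps\}$. An integration along rays gives $a^2\kappa\ls\mathcal E$. We claim that
\begin{equation}\label{poin}
(1-a)^2\ls\eps^{1-d}\mathcal E.
\end{equation}
Since $\eps^{1-d}\ls1/\kappa$, this will prove that $\kappa\ls\kappa_i$.

To prove \eqref{poin}, rescale so that $x_{Q_i}=0$ and $\ell(Q_i)=1$. Let $\mu$ be the probability measure on $\Gamma_i$ that gives the same mass to all the descendants of a given generation. We sort pairs of points by their last common ancestor, and get
\[
\iint\frac{d\mu(y)d\mu(y')}{|y-y'|^s}\ls\sum_{k\ge0}(N\eps_-^s)^{-k}\,N^{-2}\sum_{j\ne l}|z_j-z_l|^{-s}\ls1,
\]
because $s<n-1$ and $N\eps_-^s\to\infty$ as $h\to0$. For $y\in\Gamma_i$, \cite[Lemma 7.16]{GT} gives $|1-a|\ls\int_{B(0,4)}|\nabla\varphi(X)||X-y|^{1-n}dX$. We integrate against $\mu$, apply Cauchy-Schwarz, and use $\delta(X)^2\le|X-y||X-y'|$. Thus
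\[
(1-a)^2\ls\mathcal E\iint\Big(\int_{B(0,4)}\big(|X-y||X-y'|\big)^{1-n+m/2}dX\Big)d\mu(y)d\mu(y').
\]
The inner integral is $\ls|y-y'|^{1-d}$ if $d>1$, logarithmic if $d=1$, and bounded if $d<1$. In all cases it is $\ls|y-y'|^{-s}$, and \eqref{poin} follows by scaling.

Let $\tau=\min_{\partial B_i'}V_i$. By Harnack's inequality, $V_i\approx\tau$ for $h/16\le|X-z_i|\le3h/16$. We have $\kappa_i=\int w\nabla V_i\cdot\nabla\psi$ for every $\psi$ in the closure of the admissible class. A radial cut-off and Caccioppoli's inequality give $\kappa_i\ls\tau h^{d-1}$. The choice $\psi=\min\{1,V_i/\tau\}$ gives $\tau\kappa_i=\int w|\nabla\min\{V_i,\tau\}|^2\gtrsim\tau^2h^{d-1}$, by integrating along rays from $\partial B_i'$ to $\partial B_i$. So $\tau\approx q$.
\end{proof}

Let $v$ be the solution in $\mathcal U=B(0,3)\sm\bigcup_i\overline{B_i'}$ that equals $1$ on $\partial B(0,3)$ and $0$ on the $\partial B_i'$. Set $b_\pm=m+1\pm\gamma/4$.

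\begin{lemma}\label{Lbar}
For $h$ small, $h^{b_+}\ls v\ls h^{b_-}$ on $\bigcup_i\partial B_i$.
\end{lemma}

\begin{proof}
Set $r=|X|-1$, and suppose that $h\le r\le1$. Then $\delta=r+O(h)$. Almost everywhere $\nabla\delta=(X-y)/\delta$, where $y\in\Gamma_Q$ is a nearest point. As $|y|\le1+2\eps$, we get $1\ge\partial_r\delta\ge(r-2\eps)/\delta$. Therefore
\[
\diver(w\nabla r^b)=b\,w\,r^{b-2}\big(b-1-m+O(h/r)+O(r)\big).
\]
So there are constants $A$ large and $r_0$ small such that $r^{b_+}$ is a subsolution, and $r^{b_-}$ a supersolution, in $\{Ah<r<r_0\}$.

Since $w\approx1$ on $\{r_0/2\le r\le2\}$, we have $v\ge c$ on $\{r=r_0\}$. The maximum principle gives $v\gtrsim r^{b_+}-(Ah)^{b_+}$ in $\{Ah<r<r_0\}$, so $v\gtrsim h^{b_+}$ on $\{r=2Ah\}$. Each point of $\partial B_i$ is joined to this sphere by a Harnack chain in $\mathcal U$ of bounded length: follow $\partial B_i$, and then the ray through $z_i$. This proves the lower bound.

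Let $a_j$ be the maximum of $v$ on $\{r=jAh\}$, $j=1,2$. The supersolution gives $a_2\le a_1+Ch^{b_-}$. In $\mathcal U\cap\{r<2Ah\}$, the solution $a_2-v$ lies between $0$ and $a_2$, and it equals $a_2$ on the $\partial B_i'$. Near these spheres $L$ is a multiple of a uniformly elliptic operator, so $a_2-v\ge a_2/2$ within a distance $ch$ from them. Each point of $\{r=Ah\}$ is joined to such a point by a Harnack chain of bounded length, so $a_1\le(1-c)a_2$. Hence $a_2\ls h^{b_-}$, and $v\le a_2$ on the $\partial B_i$.
\end{proof}

\begin{lemma}\label{Lrange}
If $h$ is small enough, then $2h^{n-1+\gamma}\le T(p)_{Q_i}\le\frac12h^{n-1-\gamma}$ for all $p\in\mathcal P$, all $Q$, and all $i$.
\end{lemma}

\begin{proof}
By Harnack's inequality, we can normalize the Green function with pole at infinity so that $G\approx1$ on $\partial B(0,3)$. Let $G_+$ and $G_-$ be its maximum and minimum on $\bigcup_i\partial B_i$, and define $G'_\pm$ in the same way on $\bigcup_i\partial B_i'$. By the maximum principle,
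\begin{align*}
G_-(1-V_i)\le G&\le G_+(1-V_i)&&\text{in }B_i,\\
G_-'(1-v)+cv\le G&\le G_+'+Cv&&\text{in }\mathcal U.
\end{align*}
We evaluate the first line on $\partial B_i'$ and the second one on $\partial B_i$. Lemmas \ref{Lcap} and \ref{Lbar} yield
\[
G_+\le(1-cq)G_++Ch^{b_-},\qquad G_-\ge(1-Cq-Ch^{b_-})G_-+ch^{b_+}.
\]
Observe that
\[
q=\Big(\int_{\eps/h}^1\rho^{-d}d\rho\Big)^{-1}\gtrsim(\eps_-/h)^s\ge h^{m+\gamma}\ge h^{b_-}.
\]
Thus $G_+\ls h^{b_-}/q$ and $G_-\gtrsim h^{b_+}/q$, so $G_+\ls h^{-\gamma/2}G_-$.

By density we may take $\psi=V_i$ in \eqref{oinf}. The function $V_i$ is $C^1$ up to $\partial B_i$, because $w$ is Lipschitz there. Since $G$ and $1-V_i$ vanish on $\Gamma_i$, Green's formula gives
\[
\omega^\infty(\Gamma_i)=\int_{\partial B_i}G\,w|\nabla V_i|\,d\mathcal H^{n-1},\qquad\kappa_i=\int_{\partial B_i}w|\nabla V_i|\,d\mathcal H^{n-1}.
\]
So $\kappa G_-\ls\omega^\infty(\Gamma_i)\ls\kappa G_+$ for all $i$. As $N\approx h^{1-n}$, we obtain $h^{n-1+\gamma/2}\ls T(p)_{Q_i}\ls h^{n-1-\gamma/2}$. The lemma follows for $h$ small.
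\end{proof}

\subsection{The fixed point}
\begin{proof}[Proof of Theorem \ref{T3}]
Fix $h$ as in Lemma \ref{Lrange}, so that $T$ maps $\mathcal P$ to itself. Each of $\sigma(Q)$, $\ell(Q)$, and $x_Q$ is a continuous function of finitely many coordinates of $p$. So if $p^k\to p$, each $\Gamma_Q^k$ tends to $\Gamma_Q$ in Hausdorff distance, $\delta_k\to\delta$ locally uniformly, and $\sigma_k\to\sigma$ weakly. By Lemma \ref{Lstab}(i) and the separation \eqref{sep}, $T$ is continuous. The Schauder-Tychonoff theorem gives a fixed point, for which $\omega^\infty$ is a multiple of $\sigma$. We let $X\to\infty$ in (E4) and find $\omega^{A_r(x)}(E)\approx\sigma(E)/\sigma(B)$ for $E\subset B=B(x,r)$. Then (E4) gives \eqref{comp}.

Now let $T_\beta$ be the analogue of $T$ for $L_\beta$. It is continuous for the same reason, since $D_\beta$ converges locally uniformly in $\Omega$ when $p^k\to p$. For $\beta\ge1$ and $\tau\in(0,1)$, \eqref{AR} gives
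\[
c\,\tau^d(1+\tau)^{-d-\beta}\le\delta(X)^\beta\int_\Gamma|X-y|^{-d-\beta}d\sigma(y)\le C,
\]
with constants that depend only on $d$ and $C_0$. So $D_\beta/\delta\to1$ as $\beta\to\infty$, uniformly in $X$ and $p$.

We claim that $T_\beta(p)_{Q_i}/T(p)_{Q_i}\in[1/2,2]$ for $\beta$ large, for all $p$, $Q$, and $i$. Otherwise, take a sequence of counterexamples with $\beta\to\infty$, normalized so that $x_Q=0$ and $\ell(Q)=1$. Along a subsequence, $i$ is constant and the distance functions converge to the distance to an Ahlfors regular set. Both sequences of weights then have the same limit. By Lemma \ref{Lstab}(i), both sequences of harmonic measures have the same weak limit after normalization. By \eqref{sep}, the masses of $\Gamma_i$ and $\Gamma_Q$ are the integrals of two fixed cut-off functions, and their limits are positive. So the ratio tends to $1$, a contradiction.

The claim and Lemma \ref{Lrange} show that $T_\beta$ maps $\mathcal P$ to itself for $\beta\ge\beta_0$. We conclude as before.
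\end{proof}

\end{document}
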